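# Hadamard's theorem in homogeneous manifolds, and the compactness of convex surfaces in twisted geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed, strictly locally convex, immersed hypersurface of a homogeneous Riemannian manifold of dimension at least three is a sphere bounding an immersed ball. There is no hypothesis on the ambient curvature. We then prove that in the spaces $\mathbb E(\kappa,\tau)$ with $\tau\neq0$, every complete surface of positive extrinsic curvature is compact, with a universal diameter bound. All these surfaces are embedded if and only if $\kappa\le 8\tau^2$. This answers a question of Espinar, Gálvez and Rosenberg, and completes the classification of complete surfaces of constant positive extrinsic curvature in $\mathbb E(\kappa,\tau)$.

## 1. Introduction

Hypersurfaces are smooth, connected, immersed and without boundary. We call one *strictly convex* if its shape operator $A=\bar\nabla N$ is positive definite for some unit normal $N$. For a surface in a three-manifold this means $K_e=\det A>0$.

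### Previous results

Hadamard proved that a closed strictly convex surface in $\mathbb R^3$ is an embedded sphere, and Stoker treated complete surfaces. Hadamard's theorem holds in space forms [dCW] and in simply connected complete manifolds of nonpositive curvature [Al]. In nonnegative curvature, Gromov and Eschenburg [Es] showed that the hypersurface bounds an immersed ball. If the curvature is only bounded below by $-k^2$, this is known when the principal curvatures exceed $k$ [An]. See [dL] for a survey and [Gh] for recent work under a sign condition on the curvature.

Many homogeneous manifolds have curvature of both signs. The most studied are the simply connected spaces $\mathbb E(\kappa,\tau)$, which fibre over the surface of constant curvature $\kappa$ with bundle curvature $\tau$. For $\tau\ne0$ they are $\widetilde{\mathrm{PSL}}_2(\mathbb R)$ $(\kappa<0)$, $\mathrm{Nil}_3$ $(\kappa=0)$ and the Berger spheres $(\kappa>0)$.

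Espinar, Gálvez and Rosenberg [EGR] proved the Hadamard–Stoker theorem in $\mathbb H^2\times\mathbb R$, and noted that their method handles closed surfaces in $\mathrm{Sol}_3$. They asked whether the theorem holds in $\mathrm{Nil}_3$, the Berger spheres and $\widetilde{\mathrm{PSL}}_2(\mathbb R)$. The answers so far require a lower bound on the principal curvatures $k_i$.

* Espinar and de Oliveira [EO] assume $k_i>|\tau|$, in a class of Killing submersions that includes $\widetilde{\mathrm{PSL}}_2(\mathbb R)$. They point out that the classification of complete surfaces with $K_e>0$ in that space is open, and ask about noncompact examples.
* Espinar and Rosenberg [ER] assume $k_i>|\tau|$ in $\mathrm{Nil}_3$, and $k_i\ge|\kappa-4\tau^2|/(4|\tau|)$ in Berger spheres.

Gálvez and Mira [GM] proved that for each $c>0$ there is, up to isometry, exactly one immersed *sphere* with $K_e=c$ in $\mathbb E(\kappa,\tau)$, and that it is rotational.

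### New results

**Theorem A.** *Let $M^{n+1}$, $n\ge2$, be a homogeneous Riemannian manifold, and let $F:\Sigma\to M$ be a closed strictly convex hypersurface.*

1. *$\Sigma$ is diffeomorphic to $S^n$, and $F$ extends to an immersion of the closed ball with outward normal $N$.*
2. *Suppose that on every geodesic loop $\gamma:[0,\ell]\to M$ there is a point conjugate to $\gamma(0)$ at some time in $(0,\ell)$. Then this immersion is an embedding.*

The hypothesis of (2) holds in every simply connected symmetric space, in every group $\mathbb R^n\rtimes\mathbb R$ with a left-invariant metric, and in all eight Thurston geometries. Homogeneity cannot be weakened to local homogeneity, as tubes about closed geodesics in hyperbolic manifolds show.

**Theorem B.** *Let $\tau\neq0$.*

1. *Every complete surface with $K_e>0$ in $\mathbb E(\kappa,\tau)$ is a sphere bounding an immersed ball. Its intrinsic diameter is bounded by a constant depending only on $\kappa$ and $\tau$.*
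2. *All such surfaces are embedded if and only if $\kappa\le8\tau^2$.*

*In particular, every complete surface with $K_e>0$ in $\mathrm{Nil}_3$ or $\widetilde{\mathrm{PSL}}_2(\mathbb R)$ is an embedded sphere.*

We assume neither properness, nor a bound on $|A|$, nor a positive lower bound on $K_e$. Part (1) is false in $\mathbb R^3$ and in $\mathbb H^2\times\mathbb R$, so it is the twisting of the fibration that forces compactness. Theorem B and the result of [GM] quoted above give Liebmann's theorem in these spaces. The case $\tau=0$ is in [EGR].

**Corollary C.** *For $\tau\ne0$ and $c>0$, the only complete surface with $K_e\equiv c$ in $\mathbb E(\kappa,\tau)$, up to isometry, is the rotational sphere.*

### Methods

For Theorem A we follow Gromov's plan of shrinking the hypersurface through convex ones, using a curvature flow as in [Hu, An]. The new ingredient is a speed built from Killing fields, which preserves convexity whatever the ambient curvature.

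For Theorem B we show that a very large convex surface would contain a long piece resembling a thin tube about a geodesic, and that such tubes cannot be convex. Degeneration to tubes goes back to Labourie [La], in the case of prescribed curvature. Lemma 3.2 uses the resolvent of a monotone operator, an idea of Minty [Mi]. Section 4.1 is motivated by the fact that the tangent cones of a convex set are parallel along a boundary geodesic; see [LP].

## 2. Proof of Theorem A

### 2.1. The flow

Choose Killing fields $X_1,\dots,X_m$ spanning every tangent space of $M$. Put
$$u_a=\langle X_a,N\rangle,\qquad f=\Big(\sum_a u_a^2\Big)^{1/2},\qquad H=\operatorname{tr}A .$$
Then $f$ is the restriction of a smooth positive function on the unit tangent bundle. For $0<\delta\le1$ consider
$$\partial_tF=-(\delta H+f)N. \tag{1}$$
In local graph coordinates this is a quasilinear parabolic equation, and $f$ is a first-order term. So a solution exists for a short time. As long as it stays in a compact set and $|A|$ is bounded, Schauder estimates bound all derivatives and the solution continues.

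Under a normal velocity $-uN$, the variation of $A$ is
$$\mathcal Vu=\nabla^2u+u\big(A^2+\bar R(\cdot,N)N\big).$$
Motion by a Killing field does not change $A$. Hence $\mathcal Vu_a$ is the Lie derivative of $A$ along the tangential part $X_a^\top$:
$$\mathcal Vu_a=\nabla_{X_a^\top}A+[A,\nabla X_a^\top].$$
Moreover
$$\nabla^2f=\sum_a\frac{u_a}{f}\nabla^2u_a+Q,\qquad Q=\frac1f\Big(\sum_a du_a\otimes du_a-df\otimes df\Big),$$
and $Q\ge0$ by the Cauchy–Schwarz inequality. Simons' identity gives $\mathcal VH=\Delta A+|A|^2A+Z$, where $Z$ consists of terms $\bar R*A$ and $\bar\nabla\bar R$ (see [Hu]). Therefore, along (1),
$$\partial_tA=\delta\Delta A+\nabla_VA+[A,\Omega]+\delta|A|^2A+Q+\delta Z \tag{2}$$
for some vector field $V$ and endomorphism field $\Omega$. On a fixed compact subset of $M$,
$$0\le Q\le C(1+|A|^2),\qquad |Z|\le C(1+|A|), \tag{3}$$
with $C$ independent of $\delta$.

### 2.2. Convexity is preserved

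Let $d$ be the intrinsic diameter of $\Sigma$, and choose $\varepsilon>0$ with $A\ge3\varepsilon$. Fix $o\in M$, let $\mathcal K=\bar B(o,d+2)$, and let $c>0$ be a lower bound for $f$ over $\mathcal K$.

The Christoffel symbols of normal coordinates vanish at $o$. So there is $r>0$ such that every closed hypersurface in $B(o,r)$ with $A\ge\varepsilon$ is strictly convex for the Euclidean metric of these coordinates. By Hadamard's theorem in $\mathbb R^{n+1}$, it bounds an embedded smooth ball. Fix $t_*>0$ with $de^{-c\varepsilon t_*}<r$.

We keep the flow inside $\mathcal K$ as follows. Let $\chi$ be a smooth function supported in $\mathcal K$ and equal to $1$ on $\bar B(o,d)$. The quantity
$$(\partial_t-\delta\Delta)(\chi\circ F)=-f\,d\chi(N)-\delta\operatorname{tr}_{T\Sigma}\bar\nabla^2\chi$$
is bounded independently of $\delta$ and of the solution. By the maximum principle, a solution starting in $\bar B(o,d)$ stays in $\mathcal K$ for a definite time $t_1$. At the times $0,t_1,2t_1,\dots$ we move the hypersurface by an isometry so that it passes through $o$, and restart (1).

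While $A\ge\varepsilon$, the induced metric satisfies
$$\partial_tg=-2(\delta H+f)\langle A\cdot,\cdot\rangle\le-2c\varepsilon g. \tag{4}$$
So the diameter stays at most $d$, and every restart takes place in $\bar B(o,d)$.

For $0<\eta\le1$ and $t\le t_*$ put
$$S=A-\big(\eta H+\varepsilon(2-t/t_*)\big)I .$$
By (2) and its trace,
$$\partial_tS=\delta\Delta S+\nabla_VS+[S,\Omega]+\delta|A|^2S+\mathcal R,$$
and by (3),
$$\mathcal R\ge \varepsilon/t_*+\delta\varepsilon|A|^2-C\eta(1+|A|^2)-C\delta(1+|A|).$$
If $C\eta\le\delta\varepsilon/2$, then $\mathcal R\ge\varepsilon/t_*-C'\delta$, where $C'$ depends only on $C$ and $\varepsilon$.

Choose $\delta$ so that $\varepsilon/t_*>C'\delta$. Then choose $\eta$ so that $C\eta\le\delta\varepsilon/2$ and $S>0$ initially. At a first null vector $v$ of $S$, the equation would give $\langle\partial_tS\,v,v\rangle>0$, which is impossible. Isometries do not affect $S$. Hence
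$$A\ge(\eta H+\varepsilon)I \tag{5}$$
for as long as the flow exists in $[0,t_*]$.

### 2.3. The hypersurface becomes small

If the flow reaches time $t_*$, its diameter is then less than $r$, by (4).

Otherwise $|A|$ blows up. Choose times $t_j$ approaching the singular time at which $\lambda_j=\max|A|$ is at least all its earlier values. Rescale space by $\lambda_j$ about a point of maximum, and time by $\delta\lambda_j^2$. The term $f$ disappears in the limit. By the interior estimates, a subsequence converges smoothly to a complete mean curvature flow in $\mathbb R^{n+1}$ for $t\le0$. It satisfies $A\ge\eta HI\ge0$, and $|A|=1$ at a point at time $0$.

By the strong maximum principle $H>0$ at time $0$. That time slice is therefore strictly convex, so it bounds a convex region [Sa]. Hamilton [Ha] proved that a complete strictly convex hypersurface bounding a region of $\mathbb R^{n+1}$, $n\ge2$, with $A\ge\eta HI$ for some $\eta>0$, is compact. So the diameter at time $t_j$ is $O(1/\lambda_j)$.

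In both cases we reach a hypersurface with $A\ge\varepsilon$ and diameter less than $r$. It bounds a ball.

### 2.4. Filling and embedding

Undo the isometries used at the restarts. The speed in (1) is positive, so each time interval gives an immersed collar $\Sigma\times[a,b]\to M$. Attach these finitely many collars to the final ball. We obtain a ball $W$ and an immersion $W\to M$ extending $F$. This proves (1).

Give $W$ the pulled-back metric. Its boundary is strictly convex. So a shortest path between two points of $W$ is a geodesic that meets the boundary only at its ends, transversally, and has no conjugate point before its end. If two distinct points of $W$ had the same image, this path would map to a loop violating the hypothesis of (2). ∎

We check the examples listed in the introduction.

* In a simply connected symmetric space, the cut point along a geodesic is its first conjugate point [Cr]. A loop has a cut point by time $\ell/2$.
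* A left-invariant metric on $\mathbb R^n\rtimes\mathbb R$ has the form $dz^2+g_z(dx,dx)$, and the covector $p=g_z(\dot x,\cdot)$ is constant along geodesics. If $p\neq0$, then $p(x)$ increases strictly. If $p=0$, then $z$ is strictly monotone. So there are no loops.

This covers seven Thurston geometries. The eighth, $\widetilde{\mathrm{PSL}}_2(\mathbb R)$, is treated in Section 5.

## 3. Proof of Theorem B(1)

By scaling and a choice of orientation, assume $\tau=1$, and write $\mathbb E=\mathbb E(\kappa,1)$. The vertical unit Killing field $\xi$ satisfies $\bar\nabla_X\xi=X\times\xi$. A plane with unit normal $n$ has sectional curvature $1+(\kappa-4)\langle n,\xi\rangle^2$; see [Da]. The case $\kappa=4$ follows from the Bonnet–Myers theorem and Theorem A, so in Sections 3 and 4 we assume $\kappa\ne4$.

The connection $D_XY=\bar\nabla_XY-X\times Y$ is metric, has the same geodesics as $\bar\nabla$, and satisfies $D\xi=0$. On a strictly convex surface $\Sigma$ put
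$$\nu=\langle N,\xi\rangle,\qquad T=\xi-\nu N,\qquad JX=N\times X,\qquad B=A+J .$$
Then $\langle BX,X\rangle>0$ for $X\ne0$. The tangential part of $D$ is the Levi-Civita connection $\nabla$ of $\Sigma$, and
$$D_XN=BX,\qquad d\nu(X)=\langle BX,T\rangle,\qquad\nabla_XT=-\nu BX. \tag{6}$$
The Gauss curvature of $\Sigma$ is $K=K_e+1+(\kappa-4)\nu^2$. Fix $\nu_1\in(0,1)$, depending only on $\kappa$, such that
$$K\ge\tfrac12\quad\text{wherever }|\nu|\le\nu_1. \tag{7}$$
A *pole* is a zero of $T$.

An *$(\eta,L)$-ridge* is a curve $c:[0,L]\to\Sigma$ with a unit field $v$ along it, tangent to $\Sigma$, such that
$$\int_0^L\big(|\dot c-v|+|D_tv|+|D_tN|\big)\,dt\le\eta .$$
Thus a ridge is almost an ambient geodesic, along which $N$ is almost $D$-parallel. The following is proved in Section 4.

**Proposition 3.1.** *For each $\nu_0>0$ there are $\eta,L>0$ such that no complete strictly convex surface in $\mathbb E$ has an $(\eta,L)$-ridge with $|\nu(c(0))|\ge\nu_0$.*

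From now on $\Sigma$ is complete and strictly convex.

**Lemma 3.2.** *For each $\nu_0>0$ there is $R(\nu_0)$, independent of $\Sigma$, with the following property. Every point with $|\nu|\ge\nu_0$ is joined to a pole by a path of length at most $R(\nu_0)$ on which $\nu\ne0$.*

*Proof.* Replacing $\xi$ by $-\xi$ if necessary, we may assume that $\nu\ge\nu_0$ at the given point. We may also assume $\nu_0\le1/2$. Take $\eta\le1/4$ and $L\ge1$ from Proposition 3.1, and put $e_0=\eta^2/(9L)$ and $\theta=e_0/4$.

We use curves solving
$$\dot c+B\dot c=v \tag{8}$$
for a unit tangent field $v$. They satisfy
$$|\dot c|\le1,\qquad |\dot c-v|=|D_tN|=|B\dot c|,\qquad\langle B\dot c,v\rangle\ge|B\dot c|^2>0 .$$

*Step 1: reaching $|T|\le\theta$.* While $|T|>\theta$, solve (8) with $v=T/|T|$. By (6),
$$\dot\nu\ge\theta|B\dot c|^2,\qquad |D_tv|\le|D_tT|/\theta\le|B\dot c|/\theta .$$
No time interval of length $L$ gives a ridge. By Cauchy–Schwarz, $\int|B\dot c|^2\ge\theta^2e_0$ on each such interval, so $\nu$ increases there by at least $\theta^3e_0$. After a bounded time we therefore reach a point $p$ with $\nu(p)>0$ and $|T(p)|\le\theta$.

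*Step 2: finding a pole.* For each unit vector $v_0\in T_p\Sigma$, solve (8) together with $\nabla_tv=0$, $c(0)=p$, $v(0)=v_0$. Now $|D_tv|\le|B\dot c|$. Since there is no ridge, $\int_0^L|B\dot c|^2>e_0$. Hence there is a unique time $t(v_0)\in(0,L)$, continuous in $v_0$, with $\int_0^{t(v_0)}|B\dot c|^2=e_0$.

Up to that time $\nu$ changes by at most $\sqrt{Le_0}=\eta/3$, so $\nu\ge1/2$. Thus
$$\frac d{dt}\langle T,v\rangle=-\nu\langle B\dot c,v\rangle\le-\tfrac12|B\dot c|^2 ,$$
and $\langle T,v\rangle\le\theta-e_0/2<0$ at time $t(v_0)$.

Parallel transport $T(c(t))$ back to $p$ along $c$. This defines a continuous vector field on the disc $\{tv_0:0\le t\le t(v_0)\}\subset T_p\Sigma$, with negative radial component on the boundary. The field has a zero, which corresponds to a pole. ∎

Let $\varphi_t$ be the flow of $T$. It is complete because $|T|\le1$. By (6),
$$T\nu=\langle AT,T\rangle,\qquad \operatorname{Lie}_Tg=-2\nu\langle A\cdot,\cdot\rangle,\qquad dT^\flat=-2\nu\,d\mathrm{area}. \tag{9}$$

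**Lemma 3.3.** *Let $U$ be a component of $\{\nu>0\}$. Then $U$ contains exactly one pole, which attracts all of $U$. The sets $U_t=U\cap\{\nu\ge t\}$, $t>0$, are compact, and $U$ has finite area.*

*Proof.* By Lemma 3.2, $U$ contains a pole $o$. It is a sink, since $\nabla T=-B$ there. By (9), the forward flow preserves $U$ and does not increase lengths in $U$. So the basin of $o$ is both open and closed in $U$, and $o$ is the only pole in $U$. Lemma 3.2 now shows that $U_t$ is bounded, hence compact.

On $U\setminus\{o\}$ put $e_1=-T/|T|$, $e_2=Je_1$ and
$$\omega(X)=\langle\nabla_Xe_1,e_2\rangle=\nu\langle BX,e_2\rangle/|T| .$$
For $0<t<1$, the boundary $\partial U_t$ is smooth and $e_1$ points out of $U_t$. A positively oriented tangent vector $X$ of $\partial U_t$ therefore has $\langle X,e_2\rangle>0$. By (6) it also has $BX\perp e_1$. Since $\langle BX,X\rangle>0$, it follows that $\omega(X)>0$.

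The field $e_1$ has index one at $o$, so
$$\int_{U_t}K=2\pi-\int_{\partial U_t}\omega<2\pi .$$
By (7), $K\ge1/2$ on $U\setminus U_{\nu_1}$. Letting $t\to0$ shows that $U$ has finite area. ∎

The same statement holds for the components of $\{\nu<0\}$, with time reversed.

*End of the proof of Theorem B(1).* Suppose that $\nu$ never vanishes. By Lemma 3.3 and (7), $K\ge1/2$ outside a compact set. So $\Sigma$ contains no ray and is compact. By (9), the minimum of $|\nu|$ is attained at a pole. Then every point is a pole, which contradicts Lemma 3.3.

So let $\Gamma$ be a component of $\{\nu=0\}$. It is a regular curve transverse to $T$. Let $U^\pm$ be the adjacent components of $\{\pm\nu>0\}$, with poles $o^\pm$. The orbit of each $x\in\Gamma$ runs from $o^-$ to $o^+$ and meets $\Gamma$ only once. Put
$$\mathcal I(x)=\int_{-\infty}^{\infty}|T(\varphi_tx)|^2\,dt .$$
This is the integral of $T^\flat$ along the orbit. It is finite because the convergence to the poles is exponential.

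Apply Stokes' theorem and (9) to the region swept out by an arc of $\Gamma$ from $x$ to $x'$. This gives
$$|\mathcal I(x)-\mathcal I(x')|\le2\operatorname{area}(U^+\cup U^-).$$
So $\mathcal I$ is bounded on $\Gamma$. The orbit of $x$ reaches the compact set $U^+_{1/2}$ after a length of at most $2\mathcal I(x)$, because $|T|\ge1/2$ until then. Hence $\Gamma$ is bounded, and therefore compact.

The union of the orbits through $\Gamma$ is open, and it becomes compact on adding $o^\pm$. Since $\Sigma\setminus\{o^+,o^-\}$ is connected, this compact set is all of $\Sigma$. Thus $\Sigma$ is compact and has exactly two poles, and Theorem A applies.

Finally, by (7) and the second variation formula, every minimizing segment of length $5>\pi\sqrt2$ contains a point with $|\nu|>\nu_1$. If $\operatorname{diam}\Sigma\ge10$, every point is an endpoint of such a segment, and so lies within $5+R(\nu_1)$ of one of the two poles. In all cases $\operatorname{diam}\Sigma\le4(5+R(\nu_1))$. ∎

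## 4. Proof of Proposition 3.1

Suppose that complete strictly convex surfaces $\Sigma_j$ have $(\eta_j,L_j)$-ridges starting where $|\nu|\ge\nu_0$, with $\eta_j\to0$ and $L_j\to\infty$. We pass to subsequences freely.

Centre each ridge at its midpoint, and move that point to a fixed point by an isometry preserving $\xi$ and the orientation. By Gronwall's inequality, $(c_j,N\circ c_j)$ converges locally uniformly to $(\gamma,N_0)$. Here $\gamma$ is a complete unit-speed geodesic, and $N_0$ is a $D$-parallel unit normal field along it with $|\langle N_0,\xi\rangle|\ge\nu_0$. In particular, the component of $\xi$ normal to $\gamma$ has constant length $\sigma\ge\nu_0$.

Identify the normal planes of $\gamma(s)$ with $\mathbb R^2$ by an oriented $\bar\nabla$-parallel frame. Write $e=e(\phi)=(\cos\phi,\sin\phi)$ and $e^\perp=e'(\phi)$. In this frame, $D$-parallel normal fields rotate at unit speed. Choose the frame so that the normal component of $\xi$ is $\sigma e(s)$, and put
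$$\psi=\phi-s .$$
Then $N_0$ corresponds to a line $\psi=\psi_0$ in the $(s,\phi)$-plane. The Jacobi operator $R(s)=\bar R(\cdot,\gamma')\gamma'$ satisfies
$$\alpha:=\langle Re,e\rangle=1-\Lambda\sin^2\psi,\qquad \beta:=\langle Re^\perp,e\rangle=-\Lambda\sin\psi\cos\psi, \tag{10}$$
where $\Lambda=(4-\kappa)\sigma^2\ne0$.

We first show that $\Sigma_j$ collapses onto $\gamma$. We then rescale the thin tube to obtain a linear problem, and show that this problem has no solution.

### 4.1. Collapse onto the geodesic

**Lemma 4.1.** *Let $h$ be $C^{1,1}$ on a strip $|\phi-s|<\delta_0$, and put $P=|h|+|h_s|+|h_\phi|$. Suppose that $P=0$ on the line $\phi=s$, and that almost everywhere*
$$h_{ss}\le CP,\qquad h_{\phi\phi}\ge-CP. \tag{11}$$
*Then $h=0$ on a strip $|\phi-s|<\delta_1$, where $\delta_1>0$ depends only on $C$ and $\delta_0$.*

*Proof.* For small $\delta$, let $\varrho=\delta^2-s^2-(\phi-s)$ and $\Omega=\{\phi>s,\ \varrho>0\}$. The hypotheses are invariant under translation along the line and under $(s,\phi)\mapsto(-s,-\phi)$. So it suffices to prove that $h=0$ on $\Omega$.

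Put $\Xi=\varrho_+^4$. On $\Omega$, both $\Xi_{ss}$ and $\Xi_{\phi\phi}$ lie between $6\varrho^2$ and $24\varrho^2$. Replace $h$ by zero on $\{\phi<s\}$; it is still $C^{1,1}$. Integration by parts gives $\int\Xi_{ss}h_{\phi\phi}=\int\Xi_{\phi\phi}h_{ss}$. Hence
$$\int_\Omega\Xi_{ss}(h_{\phi\phi}+CP)+\Xi_{\phi\phi}(CP-h_{ss})=C\int_\Omega(\Xi_{ss}+\Xi_{\phi\phi})P .$$
Both terms on the left are nonnegative, so
$$\int_\Omega\varrho^2\big(|h_{ss}|+|h_{\phi\phi}|\big)\le C'\int_\Omega\varrho^2P .$$

Each point of $\Omega$ is joined to the line $\phi=s$ by a segment parallel to the $s$-axis and by one parallel to the $\phi$-axis. These segments have length at most $\delta^2$, and $\varrho$ increases along them towards the line. Integrating along them gives
$$\int_\Omega\varrho^2P\le2\delta^2\int_\Omega\varrho^2\big(|h_{ss}|+|h_{\phi\phi}|\big).$$
If $2C'\delta^2<1$, then $P=0$ on $\Omega$. ∎

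Fix a small $r>0$ depending only on $\mathbb E$, and let $\Sigma_j^r$ be the outer parallel surface $p\mapsto\exp_p(rN)$. By comparison for the Riccati equation along the normal geodesics, it is a complete immersed surface whose shape operator satisfies
$$\mathcal P\le A^r\le\mathcal S. \tag{12}$$
Here $\mathcal P$ is the value at time $r$ of the Riccati solution with initial value $0$, and $\mathcal S$ is the shape operator of the geodesic sphere of radius $r$. Both are bounded smooth functions of the point and unit normal of $\Sigma_j^r$.

The surfaces $\Sigma_j^r$ are thus locally graphs of uniform size with uniform $C^2$ bounds. As pointed immersions, they subconverge in $C^1_{\rm loc}$ to a complete $C^{1,1}$ surface $\Sigma_\infty$. The limit satisfies (12) almost everywhere, because second derivatives converge weakly.

The limit of the ridges shows that $\Sigma_\infty$ is tangent to the tube
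$$(s,\phi)\mapsto\exp_{\gamma(s)}(re(\phi))$$
along the whole line $\psi=\psi_0$. Over a strip of uniform width about this line, $\Sigma_\infty$ is a radial graph $\exp_{\gamma(s)}((r+h)e(\phi))$.

The second fundamental form of such a graph is a negative multiple of the coordinate Hessian of $h$, plus terms of lower order. So (12) gives
$$h_{ss}\le\Phi_1(s,\phi,h,dh),\qquad h_{\phi\phi}\ge\Phi_2(s,\phi,h,dh),$$
where the $\Phi_i$ are smooth, with bounds uniform in $(s,\phi)$.

On the tube itself, $\partial_s$ is a Jacobi field along the radial geodesic with zero initial derivative, and $\partial_\phi$ is one with zero initial value. So the shape operator of the tube agrees with $\mathcal P$ on $\partial_s$ and with $\mathcal S$ on $\partial_\phi$. Hence $\Phi_i(s,\phi,0,0)=0$, and (11) holds.

By Lemma 4.1, $\Sigma_\infty$ coincides with the tube on a strip of uniform width. Repeating the argument at the edges of this strip, we obtain the whole tube, parametrized by $\mathbb R^2$. Now flow back a distance $r$ along the normals. We conclude:

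$(\ast)$ *There are local homeomorphisms $\iota_j$ from discs exhausting $\mathbb R^2$ into $\Sigma_j$, such that the position and normal of $\Sigma_j$ at $\iota_j(s,\phi)$ converge locally uniformly to $(\gamma(s),e(\phi))$.*

No periodicity in $\phi$ is asserted, since the cross-sections of $\Sigma_j$ may spiral.

### 4.2. A support function

Fix $\ell>0$ less than the injectivity radius of $\mathbb E$. Let $\gamma_j$ extend the shortest geodesic from $\iota_j(0,0)$ to $\iota_j(\ell,0)$, so that $\gamma_j\to\gamma$. Use Fermi coordinates $(s,y)\in\mathbb R\times\mathbb R^2$ along $\gamma_j$, with parallel frames converging to the one chosen above. Below, every statement is meant on a given compact set of parameters and for large $j$, and $o(1)$ tends to zero uniformly on that set.

On the piece of $\Sigma_j$ given by $(\ast)$ we have $|y|=o(1)$. Since $|y|<1$, there is a unique positive multiple of $N^\flat$ of the form
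$$\vartheta=\langle e(\phi)-y,dy\rangle-q\,ds .$$
This defines smooth functions $q=o(1)$ and $\phi$ on the piece. We choose the branch of $\phi$ so that $(s,\phi)\circ\iota_j$ converges to the identity.

Convexity says that $(\bar\nabla_X\vartheta)(X)>0$ for every nonzero tangent vector $X=(\dot s,\dot y)$. In terms of the Christoffel symbols $\bar\Gamma$,
$$\langle e^\perp\dot\phi-\dot y,\dot y\rangle-\dot q\dot s>\vartheta(\bar\Gamma(X,X)).$$
In Fermi coordinates $\bar\Gamma=O(|y|)$ and $\bar\Gamma^y_{ss}=R(s)y+o(1)|y|$. Absorbing the mixed terms, we get
$$\dot\phi\langle e^\perp,\dot y\rangle-\dot q\dot s\ge\tfrac12|\dot y|^2+\big(\langle Ry,e\rangle-o(1)|y|\big)\dot s^2. \tag{13}$$

In particular, $\dot s=\dot\phi=0$ forces $X=0$, so $(s,\phi)$ are local coordinates. A local homeomorphism uniformly close to the identity on a large disc restricts to a covering of degree one over a smaller disc. We may therefore regard $y$ and $q$ as smooth functions of $(s,\phi)$ on any fixed rectangle.

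Define $k=\langle y,e\rangle-\frac12|y|^2$. Since $\vartheta$ vanishes on the surface,
$$k_s=q,\qquad k_\phi=\langle y,e^\perp\rangle .$$
Let $\varepsilon_j>0$ be the maximum of $|y|$ on $[-1,1]\times[-5,5]$. Put
$$u=u_j=k/\varepsilon_j,\qquad z=z_j=y/\varepsilon_j,\qquad \mathcal Lu=u_{ss}+\beta u_\phi+\alpha u .$$
These functions have three properties.

* **(a)** $u_\phi=\langle z,e^\perp\rangle$ and $u=\langle z,e\rangle+o(1)|z|$.
* **(b)** $\mathcal Lu\le o(1)|z|$ and $u_{\phi\phi}+u\ge-o(1)|z|$.
* **(c)** $u(s,\phi')\ge u(s,\phi)+\langle z(s,\phi),e(\phi')-e(\phi)\rangle$ whenever $|\phi'-\phi|\le3$.

Property (a) is immediate. Property (b) follows from (13), with $X=\partial_s$ and $X=\partial_\phi$.

For (c), fix $s$ and write $y(t)=y(s,t)$. By (13), $y'(t)$ is a positive multiple of $(e(t)-y)^\perp$. So the $t$-derivative of $\langle y(t),e(\phi')\rangle-\frac12|y(t)|^2$, which equals $\langle y'(t),e(\phi')-e(t)\rangle$, is a positive multiple of
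$$\sin(\phi'-t)+o(1)|\phi'-t| .$$
On $|t-\phi'|\le3$ the function is therefore largest at $t=\phi'$. This is (c).

We record one consequence.

* **(d)** If $u(s,\cdot)\le M$ on a compact interval $\mathcal J$ of length at least $6$, and $0<\delta\le1$, then $|z(s,\phi)|\le CM/\delta$ at the points of $\mathcal J$ at distance at least $\delta$ from its ends.

Indeed, at distance at least $3$ from the ends, (a) and (c) give $|z|\le2M$. Then (c) gives $u\ge-3M$ on all of $\mathcal J$. Finally, (a) and (c) with $\phi'=\phi\pm\delta$ give $|u_\phi|\le CM/\delta$.

### 4.3. The rescaled functions are locally bounded

**Lemma 4.2.** *The sequence $z_j$ is bounded on every compact subset of $\mathbb R^2$.*

*Proof.* Call a compact interval $\mathcal J$ of length greater than $7$ *good* if, for some nondegenerate compact interval $I$, the integrals $\int_I\max_{\phi\in\mathcal J}|z_j|\,ds$ are bounded. The interval $[-5,5]$ is good. It suffices to prove the next two claims and apply them alternately.

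*Claim 1. If $\mathcal J$ is good, then $z_j$ is locally bounded on $\mathbb R\times\operatorname{int}\mathcal J$.*

We have $|u|\le C|z|$ and $u_{ss}\le C|z|$. So for $\phi\in\mathcal J$, the function $u(\cdot,\phi)$ on $I$ is the sum of a concave function bounded in $L^1$ and a function bounded in $C^1$. Hence $|u|+|u_s|\le C$ at the midpoint $s_0$ of $I$.

Fix $t_0>0$. For $t\le t_0$, let $M(t,a)$ be the maximum of $|z|$ over $|s-s_0|\le t$ and over the points $\phi\in\mathcal J$ at distance at least $a$ from the ends. Taylor's formula and (d) give, for $a+\delta\le1/2$,
$$M(t,a+\delta)\le\frac C\delta\Big(1+\int_0^t(t-t')M(t',a)\,dt'\Big).$$
Iterate this, using $\delta i^{-3/2}$ in place of $\delta$ at the $i$-th step. Since $\sum i^{-3/2}<3$, we obtain for $\delta\le1/6$
$$M(t_0,3\delta)\le\sum_{i\ge1}(C/\delta)^i(i!)^{3/2}\frac{t_0^{2i-2}}{(2i-2)!}<\infty .$$
Here the remainder after $i$ steps is at most $(C/\delta)^i(i!)^{3/2}t_0^{2i}M(t_0,0)/(2i)!$, which tends to zero for each fixed $j$. The bound does not depend on $j$, and Claim 1 follows.

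*Claim 2. If $b-a>7$ and $z_j$ is locally bounded on $\mathbb R\times[a,b]$, then $[a,b+\frac14]$ and $[a-\frac14,b]$ are good.*

Since $\Lambda\ne0$, (10) provides an interval $I$ of length $1/2$ such that $\beta\ge c>0$ on $I\times[b,b+\frac12]$. On this rectangle, (c) shows that $v=u+C\ge1$ for a suitable constant $C$.

Adding two instances of (c) gives $\langle z(s,\phi)-z(s,b),e(\phi)-e(b)\rangle\ge0$. Also
$$e(\phi)-e(b)=\sin(\phi-b)\,e^\perp(\phi)+(1-\cos(\phi-b))\,e(\phi).$$
Together with (a), these yield
$$v_\phi\ge-Cv. \tag{14}$$
By (b), $v_{ss}+\beta v_\phi\le Cv+o(1)|v_\phi|$. Using (14) where $v_\phi<0$, we deduce
$$v_{ss}+\tfrac c2v_\phi\le Cv .$$

Let $\chi\ge0$ be the first Dirichlet eigenfunction of $I$. Multiply by $\chi$ and integrate by parts. The boundary terms have the favourable sign because $v>0$, so
$$\frac d{d\phi}\int_I\chi v\,ds\le C\int_I\chi v\,ds .$$
Thus $\int_I\chi(s)\,v(s,b+\frac12)\,ds$ is bounded. By (14) and (d),
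$$\max_{\phi\in[a,b+1/4]}|z(s,\phi)|\le C\,v(s,b+\tfrac12).$$
Integrating over the middle half of $I$ shows that $[a,b+\frac14]$ is good. For the other end, reverse $\phi$ and choose $I$ where $\beta\le-c$. ∎

The functions $u_j$ are now locally bounded, uniformly Lipschitz in $\phi$ and uniformly semiconcave in $s$. So a subsequence converges locally uniformly to a continuous function $u$ on $\mathbb R^2$. By (d) and the choice of $\varepsilon_j$, we have $u\not\equiv0$. By (b), in the sense of distributions,
$$u_{\phi\phi}+u\ge0,\qquad\mathcal Lu\le0. \tag{15}$$
Moreover, $z_j$ vanishes at the two points used to define $\gamma_j$. So (c) gives
$$u(0,\phi)\ge0\quad\text{and}\quad u(\ell,\phi)\ge0\qquad\text{for }|\phi|<3. \tag{16}$$

### 4.4. The linear problem

**Lemma 4.3.** *Every continuous solution of (15) on $\mathbb R^2$ has the form $u=\langle Y(s),e(\phi)\rangle$, where $Y''+RY=0$.*

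*Proof.* For each $s$, let $\rho_s$ be the nonnegative measure $u_{\phi\phi}+u$. Consider the width
$$w(s,\phi)=u(s,\phi)+u(s,\phi+\pi)=\int_\phi^{\phi+\pi}\sin(t-\phi)\,d\rho_s(t)\ge0. \tag{17}$$
The coefficients of $\mathcal L$ are $\pi$-periodic in $\phi$, so $\mathcal Lw\le0$. We show that $w=0$, by testing against an explicit function for the adjoint operator
$$\mathcal L^*\zeta=\zeta_{ss}-(\beta\zeta)_\phi+\alpha\zeta .$$

On $|\psi|\le\pi/2$ put $G=\exp(-\frac\Lambda2\sin^2\psi)$ and $m=G\cos\psi$. Then $G'=\beta G$ and $m'-\beta m=-G\sin\psi$. Differentiating gives
$$m''-(\beta m)'+\alpha m=0. \tag{18}$$
Define $g(\psi)$, up to a constant, by
$$G\cos^2\psi\;g'(\psi)=\int_{-\pi/2}^\psi\beta(t)\,G(t)\cos^2t\,dt .$$
The integrand is odd, so the right side vanishes to fourth order at both ends. Hence $g$ is smooth on the closed interval, and
$$2m'g'+mg''-\beta m(1+g')=0. \tag{19}$$

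For $0\le\chi\in C_c^\infty(\mathbb R)$, let $\zeta=m(\psi)\chi(\phi+g(\psi))$ on the strip $|\psi|\le\pi/2$, and $\zeta=0$ elsewhere. This function is nonnegative, Lipschitz and compactly supported. By (18) and (19), the terms in $\chi$ and $\chi'$ cancel inside the strip, and
$$\mathcal L^*\zeta=m\,g'^2\chi''+e^{-\Lambda/2}\chi\,\mu,$$
where $\mu$ is the measure $d\phi$ on the two edges of the strip. Mollifying $\zeta$ shows that $\int w\,\mathcal L^*\zeta\le0$.

Let $\mathcal W(t)\ge0$ be the integral of $wmg'^2\,d\psi$ along the arc $\phi+g(\psi)=t$ of the strip. Let $b(t)\ge0$ be the sum of the values of $w$ at the two ends of this arc. We have proved that
$$\mathcal W''+e^{-\Lambda/2}b\le0\quad\text{on }\mathbb R .$$
A nonnegative concave function on $\mathbb R$ is constant, so $b=0$. The same argument applies to every translate of the strip by a multiple of $\pi$. Thus $w=0$ on all the lines $\psi\in\pi/2+\pi\mathbb Z$.

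By (17), $\rho_s$ vanishes between these lines. Therefore
$$w=a_i(s)|\cos\psi|\quad\text{on }|\psi-i\pi|\le\pi/2,$$
with $a_i$ continuous and nonnegative.

Now test $\mathcal Lw\le0$ against $\chi(s)\chi_1((\psi-i\pi-\pi/2)/\epsilon)$, where $0\le\chi_1\in C_c^\infty(\mathbb R)$ and $\chi_1(0)=1$. On the support, $w=O(\epsilon)$. So only the term $\epsilon^{-2}\chi\chi_1''$ contributes as $\epsilon\to0$, and we get $\int\chi\,(a_i+a_{i+1})\,ds\le0$. Hence every $a_i$ vanishes, and $w=0$.

By (17), $\rho_s=0$ for all $s$. So $u=\langle Y(s),e(\phi)\rangle$, and by (10),
$$\mathcal Lu=\langle Y''+RY,e(\phi)\rangle .$$
This is nonpositive for every $\phi$ only if $Y''+RY=0$. ∎

Apply the lemma to our limit $u$. By (16), $Y(0)=Y(\ell)=0$. Since $\ell$ is less than the injectivity radius, the Jacobi field $Y$ vanishes identically. This contradicts $u\not\equiv0$, and proves Proposition 3.1. ∎

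## 5. Proof of Theorem B(2)

We keep the normalization $\tau=1$. The fibres are lines if $\kappa\le0$, and circles of length $8\pi/\kappa$ if $\kappa>0$. Along a fibre the Jacobi operator is the identity, so the first conjugate point occurs at distance $\pi$.

**The case $\kappa<8$.** By part (1), it suffices to verify the hypothesis of Theorem A(2). It holds for closed fibres, since $8\pi/\kappa>\pi$.

Let $\gamma$ be a nonvertical unit-speed geodesic loop. Replacing $\xi$ by $-\xi$ if necessary, assume that the constant $c=\langle\gamma',\xi\rangle$ lies in $[0,1)$. The projection of $\gamma$ has constant speed and turns to the left at rate $2c$. Since it returns to its starting point, it is a circle. Let $t_1$ be its period, and let $a>0$ be the area on its left.

Rotations about the fibre through $\gamma(0)$ fix $\gamma(0)$ and $\gamma(t_1)$ and move $\gamma'(0)$. So these two points are conjugate along $\gamma$. The length of the loop is a multiple of $t_1$, so it remains to show that $\gamma(t_1)\ne\gamma(0)$.

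The form $d\xi^\flat$ is $-2$ times the area form of the base. By Stokes' theorem, $\gamma(t_1)$ is the vertical translate of $\gamma(0)$ by
$$ct_1+2a>0 .$$
This settles the case $\kappa\le0$, and shows that there are no loops at all in that case. If $\kappa>0$, the Gauss–Bonnet formula gives $\kappa a+2ct_1=2\pi$. With $x=\kappa a/(2\pi)\in(0,1]$,
$$0<ct_1+2a=(1-x)\pi+x\,\frac{4\pi}\kappa<\frac{8\pi}\kappa .$$
So again $\gamma(t_1)\ne\gamma(0)$.

**The case $\kappa=8$.** The surface is compact by part (1). It therefore remains strictly convex for nearby Berger metrics on $S^3$ with $\kappa<8$. By the previous case it is embedded.

**The case $\kappa>8$.** Choose $b$ with $4\pi/\kappa<b<\pi/2$. In Fermi coordinates $(s,y)$ along a fibre, consider the immersed sphere
$$\Phi:=|y|^2/\epsilon^2+\sin^2s-\sin^2b=0,\qquad|s|\le b .$$
Write $y=\epsilon z$ and $r(s)^2=\sin^2b-\sin^2s$. On a tangent vector $X=(\dot s,\epsilon\dot z)$,
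$$\bar\nabla^2\Phi(X,X)=2|\dot z|^2+2(\cos2s-r^2)\dot s^2+O(\epsilon)(\dot s^2+|\dot z|^2).$$
Where $r>0$, tangency gives $|\dot z|\ge|r'\dot s|$. So the leading term is at least
$$-2r(r''+r)\dot s^2=2r^{-2}\sin^2b\cos^2b\;\dot s^2 ,$$
which is positive when $\dot s\ne0$. When $\dot s=0$, as is always the case at the two tips, the leading term equals $2|\dot z|^2$.

By compactness, the sphere is strictly convex for small $\epsilon$. Its circles at $s=4\pi/\kappa$ and $s=-4\pi/\kappa$ coincide in $\mathbb E$, so it is not embedded. ∎
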